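\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\eps}{\epsilon}

\title{The Harris criterion for the Potts model on a hierarchical lattice with bond disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diamond lattice is a sequence of recursively built graphs on which the $q$-state Potts model can be renormalized exactly. With i.i.d.\ random couplings, renormalization becomes a map on probability laws, and the Harris criterion predicts that disorder changes the critical exponents precisely when $q>q_c=4+2\sqrt2$. I prove this with no smallness or regularity assumption on the disorder. For $q\le q_c$, every nondegenerate critical law flows to the pure fixed point. At $q=q_c$ the variance decays as a universal multiple of $1/n$, and the correlation length acquires a logarithmic correction with exponent $(3+\sqrt2)/7$. For every $q>q_c$ there is a disordered fixed point of the kind predicted by Derrida and Gardner in 1984. When $q$ is close to $q_c$, I show that this fixed point is unique, attracts all nondegenerate critical laws, and determines a new universal exponent.
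\end{abstract}

\section{Introduction}

A \textit{random-bond ferromagnet} is a spin system whose couplings are sampled at random and then frozen while the spins equilibrate. The basic question is whether this randomness remains visible on large scales at the critical point. A heuristic of Harris~\cite{Harris} answers in terms of the specific heat exponent $\alpha$ of the homogeneous, or \textit{pure}, model:
\begin{enumerate}[(I)]
\item If $\alpha<0$, disorder is \textit{irrelevant}. It fades under renormalization and leaves the exponents unchanged.
\item If $\alpha>0$, disorder is \textit{relevant}. The system should flow to a random fixed point with exponents of its own.
\end{enumerate}
The heuristic is silent in the \textit{marginal} case $\alpha=0$. The general rigorous results on (II), namely the correlation length bound of Chayes, Chayes, Fisher and Spencer~\cite{CCFS} and the rounding theorem of Aizenman and Wehr~\cite{AW}, exclude the pure behavior without identifying its replacement. Results in the direction of (I) typically require weak disorder, as in the recent quenched SLE$_3$ theorem for the planar Ising model~\cite{SLE}. More is known for pinning models~\cite{GLT}.

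The Potts model on the diamond lattice is the standard test case for the full scenario, because $\alpha$ changes sign as $q$ crosses $q_c=4+2\sqrt2$ and the renormalization map is explicit. Following approximate and numerical work of Kinzel and Domany~\cite{KD} and Andelman and Berker~\cite{AB}, Derrida and Gardner~\cite{DG} carried out a formal weak-disorder expansion. It predicts a random fixed point for $q$ slightly above $q_c$. Later studies of the model are numerical~\cite{MG,IT} or concern the linearization at the pure fixed point~\cite{Efrat}. The limit theorems for hierarchical sequences in~\cite{WW,Goldstein} treat averaging recursions, which have no unstable temperature direction. To my knowledge, neither the existence of the random fixed point nor the behavior at $q_c$ has been proved, and no proof is available that strong disorder is irrelevant below $q_c$.

In this article I prove these statements. The local analysis adapts an idea of Clark~\cite{Clark} for directed polymers on the same lattice: near a marginal fixed point, the reciprocal of the variance moves at constant speed, while the higher moments contract and are controlled by powers of the variance. A separate inequality, which holds exactly when $q\le q_c$, brings disorder of any strength into the range of this local analysis.

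\subsection{The model, renormalization map, and main results}

\noindent\textbf{(a). The diamond graphs}\smallskip\\
The graph $G_0$ is one bond joining the roots $A$ and $B$. To get $G_{n+1}$, replace every bond of $G_n$ by two parallel branches of two bonds each. Thus $G_n$ has $4^n$ bonds, and its roots are at distance $2^n$.

\medskip
\noindent\textbf{(b). The random-cluster measure with random couplings}\smallskip\\
Fix a real $q\ge1$ and attach i.i.d.\ couplings $J_e\in[0,\infty]$ to the bonds. A set of open bonds has weight
\[
q^{\#\text{clusters}}\prod_{e\text{ open}}\big(e^{J_e}-1\big),
\]
where $J_e=\infty$ forces $e$ to be open. For finite couplings let $Z_n$ be the total weight. Let $T_n$ be the probability that $A$ and $B$ are connected in $G_n$, which is a function of the couplings. For integer $q\ge2$, it is the normalized correlation of the Potts spins at $A$ and $B$. For a single bond,
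\[
T_0=\tau(J):=\frac{e^J-1}{e^J+q-1}\,.
\]
I write $\mu$ for the law of $T_0$. It belongs to the space $\mathcal P$ of probability measures on $[0,1]$, which is compact in the weak topology.

\medskip
\noindent\textbf{(c). The distributional recursion and two elementary fixed points}\smallskip\\
Define
\[
D(u):=\frac{1-u}{1+(q-1)u}\qquad\text{and}\qquad F(x,y):=D(xy)\,.
\]
The map $D$ is an involution. Connection probabilities $x,y$ combine to $xy$ in series and to $D\big(D(x)D(y)\big)$ in parallel~\cite{Grimmett}. Let $\Psi\mu$ be the law of $F(X,Y)$ for independent $X,Y\sim\mu$, and put $\mu_k:=\Psi^k\mu$. Then $T_n$ has law $\mu_{2n}$.

The \textit{pure fixed point} is $\delta_{t_*}$, where $t_*\in(0,1)$ solves $qt_*^3=(1-t_*)(1-t_*^2)$. Set
\[
a:=-\partial_1F(t_*,t_*)=\frac1{1+t_*}\,,\qquad \eps:=2a^2-1\,,\qquad \nu_0:=\frac{\log 2}{\log(4a^2)}\,.
\]
To first order, $\Psi$ multiplies a shift of the mean by $-2a<-1$ and the variance by $1+\eps$. The number $\nu_0$ is the correlation length exponent of the pure model. The quantity $\eps$ increases with $q$ and vanishes when $t_*=\sqrt2-1$, that is, at $q=q_c$.

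There is also the \textit{percolation fixed point} $\pi:=(1-p_c)\delta_0+p_c\delta_1$, where $p_c:=(\sqrt5-1)/2$. Call $\mu$ \textit{critical} if $T_n$ converges in probability neither to $0$ nor to $1$. Call it \textit{nondegenerate} if it is neither a point mass nor supported on $\{0,1\}$.

\medskip
\noindent\textbf{(d). A global form of the variance recursion}\smallskip\\
The condition $2a^2\le1$ says that $|\nabla F|\le1$ at the point $(t_*,t_*)$. With a suitable weight, the same inequality holds everywhere.

\begin{lemma}\label{LemKey}
Let $1\le q\le q_c$, put $\theta:=5+7/\sqrt2$, and define
\[
w(t):=t(1-t)\big(1+(q-1)t\big)+\theta\,t^2(1-t)^2\,.
\]
Then the function
\[
\Gamma(x,y):=w\big(F(x,y)\big)-w(x)\big(\partial_1F(x,y)\big)^2-w(y)\big(\partial_2F(x,y)\big)^2
\]
is nonnegative on $[0,1]^2$. It is positive on $(0,1)^2$, except at $(t_*,t_*)$ when $q=q_c$.
\end{lemma}

\begin{remark}
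The proof treats $D$ and the product separately. By the chain rule, it therefore gives $\sum_e w(t_e)(\partial T/\partial t_e)^2\le w(T)$ for every two-terminal series-parallel network, where $t_e=\tau(J_e)$. For $q>q_c$ no positive weight has this property, as one sees by taking $t_e\equiv t_*$ on $G_1$.
\end{remark}

\noindent\textbf{(e). Two theorems and a conjecture}\smallskip\\
Put $\gamma:=1+2\sqrt2$. Both theorems involve a constant $q_1>q_c$ that does not depend on the disorder.

\begin{theorem}[Renormalization flow]\label{ThmFlow}
Let $\mu$ be any nondegenerate critical law.
\begin{enumerate}[(I).]
\item If $1\le q<q_c$, then $T_n\to t_*$ in probability, and $\Var(T_n)\sim C_\mu(2a^2)^{2n}$ for some $C_\mu>0$.
\item If $q=q_c$, then $n\Var(T_n)\to1/\gamma$, and $\sqrt n\,(T_n-t_*)$ converges in law to $\mathcal N(0,1/\gamma)$.
\item If $q>q_c$, then $\liminf_n\Var(T_n)\ge c(q)>0$. Moreover, $\Psi$ has a nondegenerate fixed point $\mu_*$, and $\mu_*(\{0,1\})=0$.
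\item If $q_c<q<q_1$, then $\mu_*$ is unique and $T_n$ converges in law to $\mu_*$. As $q\searrow q_c$, $\Var(\mu_*)\sim2\eps/\gamma$.
\end{enumerate}
\end{theorem}

To introduce a temperature, let $J_e=\beta\omega_e$. Here $\omega\in[0,\infty)$ is any nonconstant random variable with $\mathbb P(\omega>0)>p_c$. I write $\mu^\beta$ for the resulting law of $T_0$, and define the correlation length by
\[
\frac1{\xi(\beta)}:=-\lim_{n\to\infty}2^{-n}\log\min\big(\E T_n,\,1-\E T_n\big)\,.
\]
The symbol $\asymp$ means that the ratio of the two sides stays between positive constants.

\begin{theorem}[Critical exponents]\label{ThmExp}
There is a $\beta_c\in(0,\infty)$ for which $\mu^{\beta_c}$ is critical, and it is unique if $q<q_1$. The following hold as $\beta\to\beta_c$.
\begin{enumerate}[(I).]
\item If $1\le q<q_c$, then $\xi(\beta)\asymp|\beta-\beta_c|^{-\nu_0}$.
\item If $q=q_c$, then $\nu_0=1$ and $\xi(\beta)\asymp|\beta-\beta_c|^{-1}\big|\log|\beta-\beta_c|\big|^{(3+\sqrt2)/7}$.
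\item If $q>q_c$, then $\xi(\beta)\ge c\,|\beta-\beta_c|^{-1}$, whereas $\nu_0<1$.
\item If $q_c<q<q_1$, then $\xi(\beta)\asymp|\beta-\beta_c|^{-\nu_*}$ for an exponent $\nu_*>1$ that depends only on $q$. As $q\searrow q_c$, $(\nu_*-1)/(1-\nu_0)\to1/\gamma$.
\item If $q_c\le q<q_1$ and $\E\omega<\infty$, then the free energy $f(\beta):=\lim_n4^{-n}\E\log Z_n$ is twice continuously differentiable near $\beta_c$. In particular, the specific heat is finite.
\end{enumerate}
\end{theorem}

So disorder of every strength is irrelevant for the Ising model and for Potts models with at most six states, and it is relevant for seven or more states. The constant $q_1$ comes from a compactness argument and is not explicit. For $q\ge q_1$ I prove that a random fixed point exists, but I do not prove the following.

\begin{conjecture}
For every $q>q_c$, the nondegenerate fixed point is unique and attracts all nondegenerate critical laws.
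\end{conjecture}

\subsection{Further discussion}

In the polymer model of~\cite{Clark}, the mean is conserved and the variance obeys a closed recursion. Here the mean is unstable, and it is held in place only by criticality. The variance also couples to all the other moments. A M\"obius change of variable makes the nonlinear part of $F$ divisible by both arguments, and this weakens the coupling enough for the scheme of~\cite{Clark} to apply.

Several other ideas are borrowed. The formal expansion around $q_c$ goes back to~\cite{DG}. A similar local bifurcation was analyzed rigorously for the Bethe lattice spin glass in~\cite{CCCST}. Measuring the gradient of a tree recursion in an adapted metric is the potential method for correlation decay; see for instance~\cite{SSSY}. Part (III) of Theorem~\ref{ThmExp} is the argument of~\cite{CCFS}, adapted so that the disorder may have atoms.

\subsection{The rest of this article}

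Section~\ref{SecGlobal} proves Lemma~\ref{LemKey} and convergence to the pure fixed point for $q\le q_c$. Section~\ref{SecLocal} finds the asymptotics of the variance. Section~\ref{SecFixed} constructs the random fixed point and completes the proof of Theorem~\ref{ThmFlow}. Section~\ref{SecExp} proves Theorem~\ref{ThmExp}. I will decrease $q_1$ finitely many times along the way.

\section{Variance analysis at arbitrary disorder strength}\label{SecGlobal}

\subsection{Critical laws}

Write $p_k:=\int t\,d\mu_k$, $\varrho_k:=\min(p_k,1-p_k)$, and $\phi(t):=tD(t)$.

\begin{lemma}\label{LemCrit}
Let $q\geq 1$.
\begin{enumerate}[(i).]
\item The law $\mu$ is critical if and only if $\varrho_k\ge1/(8q)$ for all $k$, and otherwise $\varrho_k\to0$. The critical pairs $(q,\mu)$ form a closed set that is preserved by $\Psi$. The set of laws with $T_n\to0$ is open, and so is the set with $T_n\to1$.
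\item For $\mu\ne\delta_0,\delta_1$, the limit defining $\xi$ exists, and for all $n$,
\begin{equation}\label{Xi}
2^{-n}\log\frac1{4q\varrho_{2n}}\le\frac1\xi\le2^{-n}\log\frac{q^2}{\varrho_{2n}}\,.
\end{equation}
\item The only critical point mass is $\delta_{t_*}$, and the only critical law on $\{0,1\}$ is $\pi$. If $\Psi\mu$ is a point mass, then so is $\mu$.
\item For every $\mu$, $\ \int\phi\,d\mu_1\ge2\int t^2d\mu\int\phi\,d\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds $(1-u)/q\le D(u)\le1-u$ and $u\le1-D(u)\le qu$ give
\[
(1-p_k)/q\le p_{k+1}\le2(1-p_k)\qquad\text{and}\qquad p_k^2\le1-p_{k+1}\le qp_k^2\,.
\]
Hence each of the sequences $s_k=p_k$, $s_k=1-p_k$ and $s_k=\varrho_k$ satisfies $q^{-2}s_k^2\le s_{k+2}\le4qs_k^2$. This proves (i). It also shows that the left side of~\eqref{Xi} is nondecreasing in $n$ and the right side is nonincreasing, which proves (ii).

\smallskip\noindent Part (iii): Point masses evolve by $g(x):=D(x^2)$. Suppose that $x'=g(x)$ and $x=g(x')$ with $x\ne x'$. The relation $u=D(v)$ is equivalent to $1-u-v=(q-1)uv$. Subtracting its two instances gives $x'=D(x)$, so $x^2=x$. The increasing map $g\circ g$ therefore fixes only $0$, $t_*$ and $1$. The endpoints are attracting, so they attract every $x\ne t_*$. Laws on $\{0,1\}$ evolve by $p\mapsto1-p^2$, which is the case $q=1$ of $g$. Finally, a product of two i.i.d.\ nonnegative variables is constant only if the variables are.

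\smallskip\noindent Part (iv): Since $\phi\circ D=\phi$ and $1-xy\ge y(1-x)+x(1-y)$, I have $\phi(F(x,y))=\phi(xy)\ge y^2\phi(x)+x^2\phi(y)$. Now integrate.
\end{proof}

By (iii) and (iv), $\Psi$ preserves nondegeneracy.

\subsection{Proof of Lemma~\ref{LemKey}}

With $N:=1+(q-1)t$,
\[
D(t)=\frac{1-t}N\,,\quad 1-D(t)=\frac{qt}N\,,\quad 1+(q-1)D(t)=\frac qN\,,\quad D'(t)=-\frac q{N^2}\,.
\]
These give $w(D(t))=D'(t)^2w(t)$. Consequently,
\[
\Gamma(x,y)=D'(xy)^2\big[w(xy)-y^2w(x)-x^2w(y)\big]\,.
\]
Next write
\[
\frac{w(t)}{t^2}=(t^{-1}-1)-(q-1+2\theta)(t-1)+\theta(t^2-1)\,,
\]
and use the identity $(x^jy^j-1)-(x^j-1)-(y^j-1)=(x^j-1)(y^j-1)$ for $j=-1,1,2$. For $x,y\in(0,1)$, the bracket above becomes
\[
x^2y^2(1-x)(1-y)\Big[\frac1{xy}-(q-1+2\theta)+\theta(1+x)(1+y)\Big]\,.
\]
The last factor equals $H(\sqrt{xy})+\theta(\sqrt x-\sqrt y)^2$, where
\[
H(s):=s^{-2}+\theta\big((1+s)^2-2\big)-(q-1)\,.
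\]
The function $H$ is strictly convex. At $s_0=\sqrt2-1$ it satisfies $H(s_0)=q_c-q$ and $H'(s_0)=-2(7+5\sqrt2)+2\sqrt2\,\theta=0$. Thus $H\ge q_c-q$, with equality only at $s_0$. Since $s_0=t_*$ when $q=q_c$, the lemma follows.\qed

\subsection{Convergence to the pure fixed point}

A variable with law $\mu_k$ sits at the root of a binary tree whose $2^k$ leaves are i.i.d.\ with law $\mu$. Let $Y_j\sim\mu_j$ be independent, and define
\[
M_k(x):=x\,,\qquad M_j(x):=M_{j+1}\big(F(x,Y_j)\big)\quad\text{for }0\le j<k\,.
\]
Then $M_0$ describes the dependence of the root on any one leaf.

Each $M_j$ is a M\"obius map whose denominator has the form $1+\kappa x$ with $0\le\kappa\le q-1$. Indeed, passing from $j+1$ to $j$ replaces $\kappa$ by $Y_j(q-1-\kappa)/(1+\kappa)$. It follows that
\begin{equation}\label{Dist}
\sup_{[0,1]}|M_j'|\le q^2\inf_{[0,1]}|M_j'|\,.
\end{equation}

\begin{proposition}\label{PropGlobal}
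If $1\le q\le q_c$ and $\mu\neq\pi$ is critical, then $\mu_k\to\delta_{t_*}$.
\end{proposition}

\begin{proof}
Fix $k$ and put $u_j(x):=2^{k-j}\,\E[M_j'(x)^2]$. By~\eqref{Dist}, $\sup u_j\le q^4\inf u_j$. The Efron--Stein inequality gives
\[
\Var(\mu_k)\le2^k\,\E\big[(M_0(1)-M_0(0))^2\big]\le\sup u_0\,.
\]
Let $B_j:=\int u_jw\,d\mu_j$. By the chain rule and the symmetry of $F$,
\begin{align*}
B_j&=\iint\big[w(x)(\partial_1F)^2+w(y)(\partial_2F)^2\big]\,u_{j+1}(F)\,d\mu_j\,d\mu_j\\
&=B_{j+1}-\iint\Gamma\,u_{j+1}(F)\,d\mu_j\,d\mu_j\,.
\end{align*}
Here $\Gamma\ge0$, and $\inf u_{j+1}\ge cB_{j+1}$ with $c:=q^{-4}/\|w\|_\infty$. So $B_j\le(1-cg_j)B_{j+1}$, where $g_j:=\iint\Gamma\,d\mu_j\,d\mu_j$. Since $\mu$ is not supported on $\{0,1\}$, $\int w\,d\mu$ is positive, and I obtain
\begin{equation}\label{VarBound}
\Var(\mu_k)\le q^4\,\frac{\int w\,d\mu_k}{\int w\,d\mu}\,\exp\Big(-c\sum_{j<k}g_j\Big)\,.
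\end{equation}

Let $\Omega$ be the set of limit points of $(\mu_k)$. Its elements are critical, and $\Psi\Omega\subset\Omega$. If $\sum_jg_j=\infty$, they are point masses by~\eqref{VarBound}, so $\Omega=\{\delta_{t_*}\}$.

Otherwise $g_j\to0$, and Lemma~\ref{LemKey} shows that every $\zeta\in\Omega$ is supported on $\{0,t_*,1\}$. If $\zeta$ charged both $t_*$ and $1$, then $\Psi\zeta$ would charge $F(t_*,1)=t_*^2$, which is impossible. If $\zeta$ charged both $t_*$ and $0$, then $\Psi\zeta$ would charge $t_*$ and $1$, which was just excluded. If $\zeta$ were supported on $\{0,1\}$, then $\int w\,d\zeta=0$, and~\eqref{VarBound} would make $\zeta$ equal to $\delta_0$ or $\delta_1$. Neither is critical. Hence $\zeta=\delta_{t_*}$.
\end{proof}

\section{The moments near the pure fixed point}\label{SecLocal}

\subsection{Recursive relations for the moments}

Let $\chi:=(q-1)t_*^2$. The M\"obius map $t\mapsto F(t,t_*)$ fixes $t_*$ and $-1/\chi$, so it is linear in the coordinate
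\[
z:=\frac{t-t_*}{1+\chi t}\,.
\]
This coordinate maps $[0,1]$ increasingly onto an interval $I\subset[-1,1]$. In it, $F$ becomes a smooth symmetric function $\hF$ on $I^2$ with $\hF(x,0)=-ax$. Therefore
\begin{equation}\label{Normal}
\hF(x,y)=-a(x+y)+xy\,h(x,y)\,,
\end{equation}
where $h$ is symmetric and smooth in $(x,y,q)$. Define
\[
r_q:=\partial_2h(0,0)/a\qquad\text{and}\qquad\gamma_q:=4a\,\partial_2h(0,0)-h(0,0)^2\,.
\]
At $q=q_c$ I have $\chi=1$ and $a=1/\sqrt2$. With $r:=1+\sqrt2$, substitution gives
\[
\hF(x,y)=-\frac{a(x+y)+xy}{1+rxy}\,,\qquad h(x,y)=\frac{ar(x+y)-1}{1+rxy}\,.
\]
Thus $r_{q_c}=r$ and $\gamma_{q_c}=2r-1=\gamma$. Near $q_c$, $r_q=r+O(\eps)$ and $\gamma_q=\gamma+O(\eps)$. I also note that $0.61<a<0.71$ for $1\le q\le7$, so $2a^3<3/4$ in that range.

From now on I identify laws on $[0,1]$ with laws on $I$. For such a law, set
\[
m:=\E z\,,\qquad V:=\E z^2\,,\qquad U:=\E|z|^3\le V\,,\qquad\sigma^2:=V-m^2\,.
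\]
A prime marks the same quantity after one application of $\Psi$, and a subscript $k$ refers to $\mu_k$. In this section and the next, unspecified constants do not depend on the law and are locally uniform in $q$, unless a dependence is indicated.

\begin{lemma}\label{LemMom}
For every law,
\begin{align}
m'&=-2am+O(m^2+V^2)\,,\label{RecM}\\
V'&=2a^2(V+m^2)-\gamma_qV^2+O\big(V(|m|+U)\big)\,,\label{RecV}\\
U'&\le2a^3U+C_0V^{3/2}\,,\label{RecU}\\
\sigma'^{\,2}&\le\big(2a^2+CV^{1/2}\big)\sigma^2\,.\label{RecS}
\end{align}
\end{lemma}

\begin{proof}
Let $x,y$ be independent with the given law. For~\eqref{RecM}, insert $h(x,y)=h(x,0)+h(0,y)-h(0,0)+O(|xy|)$ into~\eqref{Normal}.

For~\eqref{RecV}, squaring~\eqref{Normal} gives $V'=2a^2(V+m^2)-4a\E[x^2yh]+\E[x^2y^2h^2]$. The expansion $h(x,y)=h(x,0)+y\,\partial_2h(0,0)+O(|xy|+y^2)$ yields
\[
\E[x^2yh]=\partial_2h(0,0)V^2+O(V|m|+VU)\,,\qquad\E[x^2y^2h^2]=h(0,0)^2V^2+O(VU)\,.
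\]
The bound~\eqref{RecU} follows from $|\hF|^3\le a^3(|x|^3+|y|^3)+C(x^2|y|+|x|y^2)$. The bound~\eqref{RecS} follows from the Efron--Stein inequality and $|\partial_1\hF(x,y)|\le a+C|y|$.
\end{proof}

The next lemma says that criticality controls the unstable direction. Its proof is in the appendix.

\begin{lemma}\label{LemMean}
There is a $\delta_0>0$ such that, for $1\le q\le7$, every critical law with $V\le\delta_0$ satisfies $|m|\le V^{3/2}$.
\end{lemma}

For such laws,~\eqref{RecV} becomes
\begin{equation}\label{RecCrit}
V'=V\Big(1+\eps-\gamma_qV+O\big(V^{3/2}+U\big)\Big)\,.
\end{equation}

\subsection{Iterating the recursive relations}

\begin{proposition}\label{PropVar}
There is a $q_1\in(q_c,7)$ such that the following hold for every nondegenerate critical law.
\begin{enumerate}[(i).]
\item If $q<q_c$, then $V_k\sim C_\mu(2a^2)^k$ with $C_\mu>0$, and $U_k=o(V_k)$.
\item If $q=q_c$, then $V_k=1/(\gamma k)+O_\mu(k^{-3/2})$ and $U_k=O_\mu(k^{-3/2})$.
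\item If $q_c<q<q_1$, then $V_k=\eps/\gamma+O(\eps^{3/2})$ and $U_k=O(\eps^{3/2})$ for all large $k$.
\end{enumerate}
In each case $|m_k|\le V_k^{3/2}$ for all large $k$.
\end{proposition}

\begin{proof}
Part (i): By Proposition~\ref{PropGlobal}, $0<V_k\to0$. Then~\eqref{RecCrit} gives $V_{k+1}=V_k(2a^2+O(V_k))$, which proves the first claim. The second follows from $U_{k+1}/V_{k+1}\le(a+o(1))U_k/V_k+CV_k^{1/2}$.

\smallskip\noindent Parts (ii) and (iii): The proof has three steps.

\smallskip\noindent\textbf{A trapping region:} I may assume $C_0\ge1$. For small $\delta\le\delta_0$, let $\mathcal R$ be the set of critical laws with $V\le\delta$ and $U\le4C_0\delta^{3/2}$. Choose $\delta$ so that the $O$-term in~\eqref{RecCrit} is at most $\delta/4$ on $\mathcal R$. Then choose $q_1$ so that $\eps\le\delta/4$ and $\gamma_q\ge1$. On $\mathcal R$,
\[
V'\le V(1+\delta/2-V)\le\delta\qquad\text{and}\qquad U'\le4C_0\delta^{3/2}\,.
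\]
So $\Psi\mathcal R\subset\mathcal R$. Note that $\mathcal R$ contains every critical law with $V\le\delta^{3/2}$.

\smallskip\noindent\textbf{Entering the region:} For $q=q_c$, every orbit under consideration enters $\mathcal R$ by Proposition~\ref{PropGlobal}. I claim that this remains true for $q_c<q<q_1$ once $q_1$ is small enough.

If not, there are $q^{(i)}\searrow q_c$ and nondegenerate critical orbits on which $V>\delta^{3/2}$ at all times. Since $\phi$ is bounded, Lemma~\ref{LemCrit}(iv) shows that the $i$th orbit contains a law $\zeta^{(i)}$ with $\int t^2d\zeta^{(i)}\le0.55$. A limit point $\zeta$ of these laws is critical for $q_c$. It differs from $\pi$, because $\int t^2d\pi=p_c>0.55$. By Proposition~\ref{PropGlobal}, some iterate $\Psi^k\zeta$ has $V<\delta^{3/2}$. This contradicts the continuity of $\Psi^k$ in $q$ and in the law.

\smallskip\noindent\textbf{The reciprocal of the variance:} On $\mathcal R$, $V'\ge(1-C\delta)V$. For small $\delta$,~\eqref{RecU} then gives
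\[
U'/V'^{\,3/2}\le0.8\,U/V^{3/2}+2C_0\,.
\]
Hence $U_k\le11C_0V_k^{3/2}$ for all large $k$, and~\eqref{RecCrit} can be rewritten as
\begin{equation}\label{Inverse}
\frac1{V_{k+1}}=\frac1{(1+\eps)V_k}+\gamma+O\big(\eps+V_k^{1/2}\big)\,.
\end{equation}
If $\delta$ was chosen small enough, the error is at most $\gamma/2$. For $\eps=0$ this gives $V_k=O_\mu(1/k)$, and substituting back gives $1/V_k=\gamma k+O_\mu(\sqrt k)$. For $\eps>0$ it gives $V_k=O(\eps)$ for large $k$, and substituting back gives $1/V_k=\gamma/\eps+O(\eps^{-1/2})$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFlow}, (I) and (II)]
Since $t-t_*=(1+\chi t_*)z+O(z^2)$,
\begin{equation}\label{Convert}
\Var(\mu_k)=(1+\chi t_*)^2V_k+O\big(U_k+m_k^2+V_k^2\big)\,,
\end{equation}
where the variance is taken in the original coordinate. At $q_c$ the prefactor equals $2$. Putting $k=2n$ gives both variance asymptotics.

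For the normal limit, let $z_k\sim\mu_k$ and fix $\ell$. By~\eqref{Normal}, $z_{k+\ell}$ equals $(-1)^\ell2^{-\ell/2}$ times a sum of $2^\ell$ independent copies of $z_k$, up to an error whose $L^2$ norm is $O_\ell(V_k)$. The variables $z_k/\sqrt{V_k}$ have mean $o(1)$, second moment $1$, and bounded third absolute moment. By the Berry--Esseen theorem, every limit point of their laws is within $C2^{-\ell/2}$ of $\mathcal N(0,1)$ in Kolmogorov distance. Now let $\ell\to\infty$.
\end{proof}

\section{The random fixed point}\label{SecFixed}

\subsection{Existence for every $q>q_c$}

A fixed point $x$ of a map is \textit{ejective} if it has a neighborhood $\mathcal O$ such that the orbit of every point of $\mathcal O\setminus\{x\}$ leaves $\mathcal O$.

\begin{theorem*}[Browder~\cite{Browder}]
A continuous map of an infinite-dimensional compact convex subset of a Banach space into itself has a fixed point that is not ejective.
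\end{theorem*}

\begin{proof}[Proof of Theorem~\ref{ThmFlow}, (III)]
By~\eqref{RecV}, every law satisfies $V'\ge(1+\eps-CV^{1/2})V$. So there is a $\delta=\delta(q)>0$ with $V'\ge(1+\eps/2)V$ whenever $V\le\delta$. In particular, $\delta_{t_*}$ is ejective.

On the compact set $\{V\ge\delta\}$, the function $V'$ is continuous, and it is positive by Lemma~\ref{LemCrit}(iii). Hence $\liminf_kV_k\ge c'(q)>0$ for every $\mu\ne\delta_{t_*}$. The critical laws with $V\ge c'(q)/2$ form a compact set without point masses, so their variances are bounded below. This proves the first assertion.

The fixed point $\pi$ is ejective as well. Suppose an orbit stays in the neighborhood of $\pi$ on which $\int t^2d\mu>0.55$ and $\varrho_0>0.3$. Then it is critical, and Lemma~\ref{LemCrit}(iv) forces $\int\phi\,d\mu=0$. So $\mu=\pi$.

The map $\mu\mapsto(2^{-j}\int t^jd\mu)_{j\ge1}$ identifies $\mathcal P$ with an infinite-dimensional compact convex subset of $\ell^2$. Browder's theorem thus gives a fixed point $\mu_*\notin\{\delta_{t_*},\pi\}$. Every fixed point of $\Psi$ is critical, so $\mu_*$ is nondegenerate by Lemma~\ref{LemCrit}(iii).

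Finally, the masses $s_0,s_1$ of $\mu_*$ at $t=0,1$ satisfy $s_0=s_1^2$ and $1-s_1=(1-s_0)^2$. Hence $s_1\in\{0,p_c,1\}$. Only $s_1=0$ is compatible with $s_0+s_1<1$, and then $s_0=0$.
\end{proof}

\subsection{Comparing two orbits}

Given a law $\bar\mu$ on $I$, with moments $\bar m,\bar V,\bar U$, define
\[
\mathcal Tg(x):=2\int g\big(\hF(x,y)\big)\,\bar\mu(dy)\,,\qquad\mathcal E:=|\bar m|+\bar U\,.
\]
The map $\Psi$ is quadratic. So for $\bar\mu=(\mu+\tilde\mu)/2$ there is the exact identity
\[
\langle\Psi\mu-\Psi\tilde\mu,g\rangle=\langle\mu-\tilde\mu,\mathcal Tg\rangle\,.
\]
Let $\Delta$ be a bounded linear functional on $C^3(I)$ that vanishes on constants. Put $\Delta':=\Delta\circ\mathcal T$, $\Delta_1:=\langle\Delta,z\rangle$, $\Delta_2:=\langle\Delta,z^2\rangle$, and
\[
\Delta_3:=\sup\big\{\langle\Delta,g\rangle:\ g(0)=g'(0)=g''(0)=0,\ \|g'''\|_\infty\le1\big\}\,.
\]
The norm $\|\Delta\|:=|\Delta_1|+|\Delta_2|+\Delta_3$ is equivalent to the dual norm of $C^3(I)$.

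\begin{lemma}\label{LemDiff}
With this notation,
\begin{align}
\Delta_1'&=\big(-2a(1-r_q\bar V)+O(\mathcal E)\big)\Delta_1+O(\bar V+\mathcal E)\big(|\Delta_2|+\Delta_3\big)\,,\label{D1}\\
\Delta_2'&=\big(2a^2-2\gamma_q\bar V+O(\mathcal E)\big)\Delta_2+O(\bar V+\mathcal E)\big(|\Delta_1|+\Delta_3\big)\,,\label{D2}\\
\Delta_3'&\le\big(2a^3+C\bar V^{1/2}\big)\Delta_3+C\bar V^{1/2}|\Delta_2|+C\bar V|\Delta_1|\,.\label{D3}
\end{align}
\end{lemma}

\begin{proof}
For $G\in C^3(I)$,
\[
\big|\langle\Delta,G\rangle-G'(0)\Delta_1-\tfrac12G''(0)\Delta_2\big|\le\|G'''\|_\infty\Delta_3\,.
\]
I apply this to $G=\mathcal Tg$. Expand~\eqref{Normal} to second order in $y$. Up to constants, and up to errors that are $O(\mathcal E)$ in $C^3$,
\begin{align*}
\mathcal Tz&=-2ax+2\bar Vx\,\partial_2h(x,0)\,,\\
\mathcal Tz^2&=2a^2x^2+2\bar V\big[x^2h(x,0)^2-2ax\,h(x,0)-2ax^2\partial_2h(x,0)\big]\,.
\end{align*}
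The coefficient of $x^2$ in the bracket is $-\gamma_q$, by the symmetry of $h$. This proves~\eqref{D1} and~\eqref{D2}.

Now let $g$ be as in the definition of $\Delta_3$, so that $|g'(u)|\le u^2$ and $|g''(u)|\le|u|$. By~\eqref{Normal},
\begin{equation}\label{Derivs}
\partial_1\hF=-a+O(|y|)\,,\qquad\partial_1^j\hF=O(|y|)\quad\text{for }2\le j\le4\,.
\end{equation}
Since $\hF(0,y)=-ay$, the chain rule gives $G'(0)=O(\bar V)$, $G''(0)=O(\bar V^{1/2})$, and $\|G'''\|_\infty\le2a^3+C\bar V^{1/2}$. This proves~\eqref{D3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFlow}, (IV)]
Apply Lemma~\ref{LemDiff} to $\Delta=\mu_k-\mu_*$, with $\bar\mu=(\mu_k+\mu_*)/2$. Proposition~\ref{PropVar} applies to both orbits. So for large $k$, $\bar V=\eps/\gamma+O(\eps^{3/2})$ and $\mathcal E=O(\eps^{3/2})$. The coefficient of $\Delta_2$ in~\eqref{D2} is then $1-\eps+O(\eps^{3/2})$. With $N:=|\Delta_2|+\eps^{3/4}\Delta_3$ and $\eps$ small, the lemma gives
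\[
|\Delta_1'|\ge1.3\,|\Delta_1|-C\eps^{1/4}N\,,\qquad N'\le\big(1-\tfrac34\eps\big)N+C\eps|\Delta_1|\,.
\]
Suppose that $|\Delta_1|>\eps^{1/8}N$ at some large time. Then $|\Delta_1'|\ge1.2\,|\Delta_1|>\eps^{1/8}N'$. The same inequality therefore holds at all later times, and $|\Delta_1|$ grows without bound, which is impossible. Hence $|\Delta_1|\le\eps^{1/8}N$ for all large $k$, and so $N'\le(1-\eps/2)N$. It follows that
\begin{equation}\label{Rate}
\|\mu_k-\mu_*\|\le C_{\mu,q}\,(1-\eps/2)^k\,.
\end{equation}
This proves convergence. Taking $\mu$ to be another nondegenerate fixed point proves uniqueness. The variance of $\mu_*$ is given by Proposition~\ref{PropVar}(iii) and~\eqref{Convert}.
\end{proof}

\section{The critical exponents}\label{SecExp}

As $\beta\to0$, $\mu^\beta\to\delta_0$. As $\beta\to\infty$, $\mu^\beta$ tends to a law on $\{0,1\}$ with mass greater than $p_c$ at $1$. By Lemma~\ref{LemCrit}(i) and connectedness, $\mu^{\beta_c}$ is critical for some $\beta_c\in(0,\infty)$. All the laws $\mu^\beta$ are nondegenerate. Near $\beta_c$, the $\beta$-derivatives of $\tau(\beta\omega)$ are bounded uniformly in $\omega$, and the first has positive mean. Outside Lemma~\ref{LemEigen}, constants in this section may depend on $q$ and on the law of $\omega$.

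\begin{proof}[Proof of Theorem~\ref{ThmExp}, (III)]
Let $\varphi(x):=\E[T_n\mid\tau(J_e)=x]$, which is the same for every bond $e$. By~\eqref{Dist}, $\sup\varphi'\le q^2\inf\varphi'$. The orthogonality of the projections of $T_n$ onto different bonds gives
\[
1\ge\Var(T_n)\ge4^n(\inf\varphi')^2\Var(\mu^\beta)\,.
\]
Hence $\partial_\beta\E T_n\le C4^n\sup\varphi'\le C2^n$ near $\beta_c$. So $\varrho_{2n}\ge1/(16q)$ whenever $2^n|\beta-\beta_c|\le c$, and~\eqref{Xi} gives the claim.
\end{proof}

From here on, $q<q_1$.

\subsection{Growth of a temperature perturbation}

Suppose that $\Delta$ is the difference of two stochastically ordered laws. This property is preserved by $\Psi$, and it implies
\begin{equation}\label{Ordered}
|\langle\Delta,g\rangle|\le\|g'\|_\infty|\Delta_1|\,,\qquad\text{so that}\qquad|\Delta_2|+\Delta_3\le C|\Delta_1|\,.
\end{equation}
In the original coordinate, $-\partial_1F(x,y)\asymp y$. Therefore
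\begin{equation}\label{OneStep}
|\Delta_1'|\asymp|\Delta_1|\int t\,d\bar\mu\,.
\end{equation}

\begin{lemma}\label{LemOrder}
Two distinct critical laws, both different from $\pi$, are never stochastically ordered. In particular, $\beta_c$ is unique.
\end{lemma}

\begin{proof}
If they were ordered, then $\Delta_1$ would never vanish along the orbits, by~\eqref{OneStep}. Each law is either $\delta_{t_*}$ or covered by Proposition~\ref{PropVar}, so $\bar V+\mathcal E$ is eventually small. Then~\eqref{D1} and~\eqref{Ordered} give $|\Delta_1'|\ge1.1\,|\Delta_1|$ at all large times, which is impossible.
\end{proof}

\begin{lemma}\label{LemEigen}
Let $q_c<q<q_1$, and let $\mathcal T_*$ be the operator $\mathcal T$ for $\bar\mu=\mu_*$. There are a number $\lambda>0$ and a function $\psi$, with $\psi'\in W^{3,\infty}(I)$ and $\frac12\le\psi'\le2$, such that $\mathcal T_*\psi+\lambda\psi$ is constant. Moreover,
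\[
\lambda^2=2\big(1-\eps/\gamma+O(\eps^{3/2})\big)\,.
\]
\end{lemma}

\begin{proof}
Define $\mathcal Su(x):=-2\int\partial_1\hF(x,y)\,u(\hF(x,y))\,\mu_*(dy)$, so that $(\mathcal T_*\psi)'=-\mathcal S\psi'$. Let $[u]:=\max_{1\le j\le3}\|u^{(j)}\|_\infty$, and let $\mathcal U$ be the set of $u\in W^{3,\infty}(I)$ with $u(0)=1$ and $[u]\le L\sqrt\eps$. This set is convex and compact in $C(I)$.

Assume $L\sqrt\eps\le\frac12$. For $u\in\mathcal U$,~\eqref{Derivs} and Proposition~\ref{PropVar}(iii) give $[\mathcal Su]\le2a^2[u]+C\sqrt\eps$ and
\[
\mathcal Su(0)=2\int\big(a-yh(0,y)\big)u(-ay)\,\mu_*(dy)=2a\big(1-r\eps/\gamma\big)+O\big((1+L)\eps^{3/2}\big)\,.
\]
Fix $L$ large and then take $\eps$ small. Since $a<1$, the continuous map $u\mapsto\mathcal Su/\mathcal Su(0)$ sends $\mathcal U$ into itself. Schauder's theorem gives a fixed point $u$. Take $\psi'=u$ and $\lambda=\mathcal Su(0)$. The formula for $\lambda^2$ follows from $4a^2=2(1+\eps)$ and $2r=\gamma+1$.
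\end{proof}

Put $\hat\nu:=r/\gamma=(3+\sqrt2)/7$ and
\[
b_k:=\begin{cases}(2a)^k&q<q_c\,,\\2^{k/2}(k+1)^{-\hat\nu}&q=q_c\,,\\\lambda^k&q_c<q<q_1\,.\end{cases}
\]
Let $d_k:=|\langle\mu_k^\beta-\mu_k^{\beta_c},z\rangle|$. Fix a small $\delta>0$, and let $K=K(\beta)$ be the first $k$ with $d_k>\delta$. By continuity, $K\to\infty$ as $\beta\to\beta_c$.

\begin{proposition}\label{PropGrowth}
Let $\beta\ne\beta_c$ be close to $\beta_c$. Then $K<\infty$. For $\beta_1,\beta_2$ in the closed interval between $\beta_c$ and $\beta$, and for $k\le K$,
\[
\big|\langle\mu_k^{\beta_1}-\mu_k^{\beta_2},z\rangle\big|\asymp|\beta_1-\beta_2|\,b_k\,.
\]
\end{proposition}

\begin{proof}
Let $\Delta^k:=\mu_k^{\beta_1}-\mu_k^{\beta_2}$, and let $m_k,V_k,U_k$ refer to the critical orbit. Fix a large $k_0$. The claim holds for $k=0$, and hence for $k\le k_0$ by~\eqref{OneStep}.

For $k_0\le k<K$, monotonicity and~\eqref{Ordered} give $\bar V=V_k+O(d_k)$ and $\mathcal E=O(|m_k|+U_k+d_k)$. By~\eqref{D1},
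\[
|\Delta_1^{k+1}|/|\Delta_1^k|=2a+O(V_k+d_k)\ge1.1\,.
\]
Applied to the pair $(\beta,\beta_c)$, this shows that $d_k$ grows geometrically on this range. Thus $K<\infty$ and $\sum_{k_0\le k<K}d_k=O(\delta)$. If $q<q_c$, then $V_k$ is summable and the proof is complete.

\smallskip\noindent\textbf{The case $q=q_c$:} Let $s_k:=(|\Delta_2^k|+\Delta_3^k)/|\Delta_1^k|$. Lemma~\ref{LemDiff} gives $s_{k+1}\le0.8\,s_k+C(V_k+d_k)$, so $s_k=O(1/k+d_k)$. Returning to~\eqref{D1} and using Proposition~\ref{PropVar}(ii),
\[
|\Delta_1^{k+1}|/|\Delta_1^k|=\sqrt2\,\big(1-\hat\nu/k\big)+O\big(k^{-3/2}+d_k\big)\,.
\]
The errors are summable, uniformly in $\beta$.

\smallskip\noindent\textbf{The case $q>q_c$:} By the ordering, $|\langle\Delta^k,\psi\rangle|\asymp|\Delta_1^k|$. Also,
\[
\langle\Delta^{k+1},\psi\rangle=-\lambda\langle\Delta^k,\psi\rangle+\langle\Delta^k,(\mathcal T-\mathcal T_*)\psi\rangle\,.
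\]
The derivative of $(\mathcal T-\mathcal T_*)\psi$ at $x$ is $2\int\psi'(\hF)\,\partial_1\hF\,(\bar\mu-\mu_*)(dy)$. The integrand is bounded in $W^{3,\infty}$ as a function of $y$. By~\eqref{Rate} and~\eqref{Ordered}, this derivative is $O\big(d_k+(1-\eps/2)^k\big)$. Hence
\[
|\langle\Delta^{k+1},\psi\rangle|\big/|\langle\Delta^k,\psi\rangle|=\lambda+O\big(d_k+(1-\eps/2)^k\big)\,,
\]
and again the errors are summable.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{ThmExp}}

\noindent\textbf{Parts (I), (II) and (IV):} Proposition~\ref{PropGrowth} and~\eqref{OneStep} give $|\beta-\beta_c|\,b_K\asymp d_K\asymp1$. I claim that $\xi(\beta)\asymp2^{K/2}$.

For $k<K$ and small $\delta$, the orbit of $\mu^\beta$ has $\varrho_k\ge1/(16q)$. So~\eqref{Xi} gives the lower bound.

For the upper bound, let $\mu_\infty\in\{\delta_{t_*},\mu_*\}$ be the limit of the critical orbit. The limit points of $\mu_K^\beta$ as $\beta\to\beta_c$ form a compact set. Each of them is stochastically ordered with respect to $\mu_\infty$, and its mean differs from that of $\mu_\infty$ by an amount in $[\delta,C\delta]$. For small $\delta$, none of them is $\pi$, by~\eqref{Ordered}. So none is critical, by Lemma~\ref{LemOrder}. By compactness and Lemma~\ref{LemCrit}(i), there is an $\ell$ such that, for all $\beta$ close to $\beta_c$,
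\begin{equation}\label{Exit}
\varrho_k<1/(8q)\qquad\text{for all }k\ge K+\ell\,.
\end{equation}
Now~\eqref{Xi} gives the upper bound.

Solving $|\beta-\beta_c|\,b_K\asymp1$ for $2^{K/2}$ proves (I) and (II). It also proves (IV), with $\nu_*:=\log2/\log\lambda^2$. Indeed, $\nu_*-1\sim\eps/(\gamma\log2)$ by Lemma~\ref{LemEigen}, while $1-\nu_0\sim\eps/\log2$.

\medskip
\noindent\textbf{Part (V):} Reducing the diamonds one generation at a time gives
\begin{equation}\label{Free}
f(\beta)=\tfrac23\log q+\E\log\Big(1+\frac{e^{\beta\omega}-1}q\Big)+\sum_{n\ge0}4^{-n-1}\!\int\log\big(1+(q-1)t_1t_2t_3t_4\big)\,d(\mu_{2n}^\beta)^{\otimes4}\,.
\end{equation}
To check this, write the Potts weight of a bond as
\[
\Big(1+\frac{e^J-1}q\Big)\Big(1+\tau(J)\big(q\mathbf 1_{\text{equal spins}}-1\big)\Big)\,.
\]
Averaging over the middle spin of two bonds in series produces no extra factor. Merging two parallel bonds with parameters $x,y$ produces the factor $1+(q-1)xy$. The resulting identity for $Z_n$ is rational in $q$, so it holds for real $q$ too.

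Each term of~\eqref{Free} is $C^2$ in $\beta$. Let $\dot\mu_k$ and $\ddot\mu_k$ be the first two $\beta$-derivatives of $\mu_k^\beta$, viewed as functionals on $C^3(I)$, and take $\bar\mu=\mu_k^\beta$ in $\mathcal T$. Then
\[
\dot\mu_{k+1}=\dot\mu_k\circ\mathcal T\,,\qquad\langle\ddot\mu_{k+1},g\rangle=\langle\ddot\mu_k,\mathcal Tg\rangle+2\langle\dot\mu_k\otimes\dot\mu_k,g\circ\hF\rangle\,.
\]
Put $v_k:=|\langle\dot\mu_k,z\rangle|$. By~\eqref{Ordered}, $|\langle\dot\mu_k\otimes\dot\mu_k,G\rangle|\le v_k^2\|\partial_1\partial_2G\|_\infty$. By Proposition~\ref{PropGrowth}, $v_k\le Cb_k$ for $k\le K$. For $k_0\le k<K$, Lemma~\ref{LemDiff} gives
\[
\|\ddot\mu_{k+1}\|\le1.5\,\|\ddot\mu_k\|+Cb_k^2\,.
\]
Since $b_{k+1}^2\ge1.9\,b_k^2$ for large $k$, it follows that $\|\ddot\mu_k\|\le Cb_k^2$ for $k\le K$.

For later times, note that in the original coordinate every $x$-derivative of $F$ is $O(y)$. So $\mathcal T$ has norm at most $Cp_k$ on $C^1$ and on $C^3$, modulo constants. By~\eqref{Exit}, $\min(p_k,p_{k+1})$ decays doubly exponentially in $k-K$, uniformly in $\beta$. Hence $v_k^2+\|\ddot\mu_k\|\le Cb_K^2\le Cb_k^2$ for $k>K$.

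The first two derivatives of the $n$th term of the series in~\eqref{Free} are therefore $O(4^{-n}b_{2n}^2)$. This is uniform for $\beta$ near $\beta_c$, and it extends to $\beta=\beta_c$ by continuity. The bound is summable, because $2\hat\nu>1$ when $q=q_c$ and $\lambda^2<2$ when $q_c<q<q_1$.\qed

\appendix
\section{Proof of Lemma~\ref{LemMean}}

Fix a small $\eta>0$. Suppose that a critical law has $V_0\le\delta_0<\eta^2$ and $|m_0|>V_0^{3/2}\ge\sigma_0^3$. As long as $\sigma_k^3<|m_k|\le\eta$, I have $V_k\le2|m_k|^{2/3}$. Then~\eqref{RecM} and~\eqref{RecS} give
\[
\frac{|m_{k+1}|}{|m_k|}=2a+O(\eta^{1/3})\,,\qquad\sigma_{k+1}^3\le\big(2a^2+C\eta^{1/3}\big)^{3/2}\sigma_k^3\,.
\]
For $1\le q\le7$, $1.2<2a<1.42$ and $(2a^2)^{3/2}/(2a)=\sqrt2\,a^2<0.72$. So if $\eta$ is small, each step multiplies $|m_k|$ by a factor in $[1.1,2]$ and multiplies $\sigma_k^3/|m_k|$ by at most $3/4$.

At the first time $k$ with $|m_k|>\eta$, it follows that
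\[
k\ge\log_2\big(\eta/\sqrt{\delta_0}\big)\qquad\text{and}\qquad\sigma_k^3\le2\eta\,(3/4)^k\,.
\]
If the lemma failed for every $\delta_0$, there would thus be critical laws with $q\in[1,7]$, $|m|>\eta$, and $\sigma$ arbitrarily small. By Lemma~\ref{LemCrit}(i), a limit point of these would be a critical point mass other than $\delta_{t_*}$. This contradicts Lemma~\ref{LemCrit}(iii).\qed

\begin{thebibliography}{99}

\bibitem{AW} M.\ Aizenman, J.\ Wehr: \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm.\ Math.\ Phys.\ \textbf{130}, 489--528 (1990).

\bibitem{AB} D.\ Andelman, A.N.\ Berker: \emph{Scale-invariant quenched disorder and its stability criterion at random critical points}, Phys.\ Rev.\ B \textbf{29}, 2630--2635 (1984).

\bibitem{Browder} F.E.\ Browder: \emph{A further generalization of the Schauder fixed point theorem}, Duke Math.\ J.\ \textbf{32}, 575--578 (1965).

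\bibitem{CCCST} J.M.\ Carlson, J.T.\ Chayes, L.\ Chayes, J.P.\ Sethna, D.J.\ Thouless: \emph{Bethe lattice spin glass: the effects of a ferromagnetic bias and external fields. I. Bifurcation analysis}, J.\ Stat.\ Phys.\ \textbf{61}, 987--1067 (1990).

\bibitem{CCFS} J.T.\ Chayes, L.\ Chayes, D.S.\ Fisher, T.\ Spencer: \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys.\ Rev.\ Lett.\ \textbf{57}, 2999--3002 (1986).

\bibitem{Clark} J.T.\ Clark: \emph{High-temperature scaling limit for directed polymers on a hierarchical lattice with bond disorder}, J.\ Stat.\ Phys.\ \textbf{174}, 1372--1403 (2019).

\bibitem{DG} B.\ Derrida, E.\ Gardner: \emph{Renormalisation group study of a disordered model}, J.\ Phys.\ A \textbf{17}, 3223--3236 (1984).

\bibitem{Efrat} A.\ Efrat: \emph{Harris criterion on hierarchical lattices: rigorous inequalities and counterexamples in Ising systems}, arXiv:cond-mat/0104407 (2001).

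\bibitem{GLT} G.\ Giacomin, H.\ Lacoin, F.L.\ Toninelli: \emph{Marginal relevance of disorder for pinning models}, Comm.\ Pure Appl.\ Math.\ \textbf{63}, 233--265 (2010).

\bibitem{Goldstein} L.\ Goldstein: \emph{Normal approximation for hierarchical structures}, Ann.\ Appl.\ Probab.\ \textbf{14}, 1950--1969 (2004).

\bibitem{Grimmett} G.\ Grimmett: \emph{The Random-Cluster Model}, Springer (2006).

\bibitem{Harris} A.B.\ Harris: \emph{Effect of random defects on the critical behaviour of Ising models}, J.\ Phys.\ C \textbf{7}, 1671--1692 (1974).

\bibitem{IT} F.\ Igl\'oi, L.\ Turban: \emph{Disordered Potts model on the diamond hierarchical lattice: numerically exact treatment in the large-$q$ limit}, arXiv:0908.3622 (2009).

\bibitem{KD} W.\ Kinzel, E.\ Domany: \emph{Critical properties of random Potts models}, Phys.\ Rev.\ B \textbf{23}, 3421--3434 (1981).

\bibitem{MG} C.\ Monthus, T.\ Garel: \emph{Critical behavior of interfaces in disordered Potts ferromagnets: statistics of free-energy, energy and interfacial adsorption}, arXiv:0711.2878 (2007).

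\bibitem{SLE} OpenAI: \emph{Quenched SLE$_3$ universality for the weak random-bond Ising model}, preprint, github.com/openai/math (2026).

\bibitem{SSSY} A.\ Sinclair, P.\ Srivastava, D.\ \v{S}tefankovi\v{c}, Y.\ Yin: \emph{Spatial mixing and the connective constant: optimal bounds}, Probab.\ Theory Related Fields \textbf{168}, 153--197 (2017).

\bibitem{WW} J.\ Wehr, J.M.\ Woo: \emph{Central limit theorems for nonlinear hierarchical sequences of random variables}, J.\ Stat.\ Phys.\ \textbf{104}, 777--797 (2001).

\end{thebibliography}
\end{document}
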